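# On the Delay Required for Linear Throughput in Fading Interference Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies a single-hop network of $K$ links with independent fast fading, fixed transmit power, and full causal channel knowledge at every node. Interference alignment gives such a network a throughput proportional to $K$, but all known schemes have a delay exponential in $K^2$. We show that this delay is unavoidable. In the first part, we prove a decoupling lemma, which limits how well side information can predict a symbol chosen after the channel has been observed. In the second part, we prove that every code of block length $e^{o(K^2)}$ has throughput $o(K)$. The encoders are arbitrary, and the result covers Rayleigh and Rician fading. Finally, for Rayleigh fading we give a matching code. Hence, the least delay that supports a small constant rate per link is $e^{\Theta(K^2)}$.

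## I. Introduction

Interference limits the throughput of a wireless network whose links share one band. In a Rayleigh fading network with $K$ links, activating only the links with strong direct gains achieves a throughput of order $\log K$ [1]. Interference alignment raises the order to $K$ by coding across many channel realizations. Its practical value therefore depends on how many realizations are needed.

Cadambe and Jafar [2] achieve $K/2$ degrees of freedom with precoders built from monomials in the channel gains. Özgür and Tse [3] adapt this scheme to phase fading, and obtain linear throughput at finite power with $e^{O(K^2)}$ realizations. Nazer *et al.* [4] achieve half of the interference-free rate by waiting for a complementary channel matrix. The delay of their scheme is traded against rate in [5] and [6]. In all of these schemes, a constant rate per link costs a delay at least exponential in $K^2$. Johnson, Aldridge and Piechocki [6], who work over a finite field, pose the least delay of *any* scheme as an open problem. Krishnasamy, Niesen and Gupta [7] ask what scaling is possible in Gaussian networks under delay and power constraints.

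The converses closest to these questions restrict the coding scheme. Bresler and Tse [8] determine the effect of finite diversity on vector space alignment for three links. For $K\ge4$ links and $L$ realizations, Li and Özgür [9] show that vector space alignment has at most $\frac K2\big(1-\frac1{11\sqrt L}\big)$ degrees of freedom. This bound and its refinements in [9] remain linear in $K$ for every $L$. Reference [7] proves an $O(\log K)$ bound for single-symbol phase alignment on a static channel. None of these results excludes a general code with linear throughput and polynomial delay.

In this paper, we determine the order of the delay exponent for the Gaussian fading network, over all causal codes. In the first part, we prove a general lemma on side information. Its dependence on the message set $\mathcal M$ is only through $\log\log|\mathcal M|$, and this quantity is eventually compared with the $K^2$ independent gains of a slot. In the second part, we divide the slots into active and inactive ones by a threshold rule. In an inactive slot, the symbols carry little new information. In the active slots, the lemma shows that the aggregate interference is smooth enough to hide the desired signal. The third part supplies the matching code, which is a Rayleigh fading version of the construction in [2], [3].

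Section II gives the model and the objectives. Section III contains the side information bounds, and Section IV proves the converse. Section V establishes the delay-throughput tradeoff, and Section VI concludes the paper. The longer proofs are in the appendices.

*Notations:*

- Logarithms are natural, $\mathbf i=\sqrt{-1}$, and $Z\sim\mathcal{CN}(0,1)$ denotes independent noise.
- $\mathsf h$ is differential entropy, and $h_b$ is the binary entropy function.
- $\mathcal L(\cdot|\cdot)$ is a conditional law, and $\mathrm{TV}$ is total variation distance.
- $\operatorname{avg}_j$ stands for $\frac1K\sum_{j=1}^K$.
- $o(1)$ refers to $K\to\infty$ with the auxiliary parameters fixed. Constants may always depend on the power and on the fading law.
- We identify $\mathbb C$ with $\mathbb R^2$. The characteristic function of $T$ is $\mathbb E e^{\mathbf i\langle\xi,T\rangle}$.

## II. Network Model and Problem Description

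### A. Network Model

In slot $t$, receiver $i\in\{1,\dots,K\}$ observes
$$Y_i(t)=\sum_{j=1}^K h_{ij}(t)X_j(t)+Z_i(t),$$
where the noises are independent $\mathcal{CN}(0,1)$ variables. The gains are i.i.d. over $i,j,t$. We assume that:

- $\mathbb E e^{c|h|^2}<\infty$ for some $c>0$;
- on some neighborhood of the origin, $h$ has a density bounded between two positive constants.

Rayleigh fading, $h\sim\mathcal{CN}(0,1)$, and Rician fading satisfy both conditions. We write $H(t)=(h_{ij}(t))$ and $H^t=(H(1),\dots,H(t))$.

### B. Coding Strategy

**Definition 1 (Code and Delay):** In a code with delay $D$, the messages $M_j$ are uniform on finite sets $\mathcal M_j$. They are independent of each other, of the gains and of the noise. Transmitter $j$ sends $X_j(t)=f_{j,t}(M_j,H^t)$ for $t\le D$, where the $f_{j,t}$ are arbitrary measurable functions satisfying
$$\frac1D\sum_{t=1}^D\mathbb E|X_j(t)|^2\le P.$$
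Receiver $i$ decodes $M_i$ from $Y_i^D$ and $\mathbf H=H^D$. The error probability $\epsilon$ is the largest of the $K$ average error probabilities.

**Definition 2 (Throughput):** The throughput and the information rate per link are
$$\mathfrak T=\frac1D\sum_j\log|\mathcal M_j|,\qquad \mathfrak I=\frac1{KD}\sum_i I(M_i;Y_i^D|\mathbf H).$$

We assume $\epsilon\le\frac12$ throughout. Fano's inequality gives
$$(1-\epsilon)\frac{\mathfrak T}{K}\le\mathfrak I+\frac{h_b(\epsilon)}D. \tag{1}$$
Revealing the other messages and using $\log(1+xy)\le\log(1+x)+\log(1+y)$, we get $I(M_j;Y_j^D|\mathbf H)\le D\log(1+\mathbb E|h|^2)+D\log(1+P)$. Fano's inequality for link $j$ then yields
$$\log|\mathcal M_j|=O(D). \tag{2}$$

### C. Objectives

**Part I: Side Information.** We bound the help that past observations give in predicting a symbol that depends on the current channel matrix.

**Part II: Throughput.** We show that $\mathfrak I\to0$ whenever $P$ is fixed and $\log D=o(K^2)$.

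**Part III: Delay-Throughput Tradeoff.** We find the order of the least $\log D$ that supports a constant rate per link.

## III. Side Information Analysis

We begin with two elementary estimates.

**Lemma 1.**

i) Let $S=\sum_{r=1}^N g_r\xi_r$, with fixed $g_r\in\mathbb C$ and independent $\xi_r$. Then
$$I(S;S+\sqrt sZ)\le\log\Big(1+\frac Ns\Big)+\log\big(1+\max_r|g_r|^2\big)+\log\Big(1+\frac1N\sum_r\mathbb E|\xi_r|^2\Big).$$
If each $g_r$ is drawn from the fading law, the middle term has mean $O(\log\log(N+2))$.

ii) For every $\gamma>0$ there is $C_\gamma$ such that $I(\xi;\xi+Z)\le\gamma+C_\gamma\mathbb E|\xi|^{1/8}$ for every $\xi$.

*Proof:* i) Use the Gaussian bound $\log(1+\operatorname{Var}(S)/s)$ and split the logarithm as above. The exponential moment gives $\mathbb E\max_r|g_r|^2=O(\log(N+1))$.

ii) The information is at most the mean divergence of $\mathcal{CN}(\xi,1)$ from the density
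$$\pi^{-1}\big[e^{-\gamma/2}e^{-|y|^2}+(1-e^{-\gamma/2})(1+|y|^2)^{-2}\big].$$
If $|\xi|^2\le\gamma/2$, the first component bounds the divergence by $\gamma$. Otherwise, the second bounds it by $C'_\gamma+2\log(2+|\xi|^2)\le C_\gamma|\xi|^{1/8}$. ∎

The main tool concerns the following setting.

- The random vector $\omega$ has independent coordinates.
- A finite-valued index $e$, independent of $\omega$, selects at most $a$ coordinates. Each coordinate is selected with probability at most $p$.
- The label $\alpha$ consists of $e$ and a finite-valued function of $e$ and the selected coordinates.
- The message $M$ takes values in a finite set $\mathcal M$ and is independent of $(\omega,e)$.
- Each value of $\alpha$ specifies a channel from $M$ to an observation $W_\alpha$. The average of $I(M;W_\alpha)$ over $\alpha$ is $\rho$.
- $Q=Q(\omega,M)$ takes at most $q$ values.

**Lemma 2 (Decoupling).** Let $B\ge1$ be an integer and let $L=\lceil\log_2(2+B\log|\mathcal M|)\rceil$. If $(L+1)ap\le B^{-2}$, there is a finite-valued $V$, generated from $M$ alone, such that $I(V;M)\le B\rho$ and
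$$\mathbb E\,\mathrm{TV}\big(\mathcal L(Q|\omega,\alpha,V,W_\alpha),\ \mathcal L(Q|\omega,V)\big)\le3\sqrt q\,B^{-1/4}.$$

*Proof:* See Appendix A. ∎

*Observation:* The difficulty is that $Q$ depends on $\omega$, so it can be tailored to the channels $W_\alpha$ that may occur. Without this dependence, the lemma would be a standard pinning argument [10]. The logarithm of the message length plays the role that the logarithm of the dimension plays in the matrix Chernoff bound [11].

## IV. Throughput Analysis

Throughout this section, we fix a sequence of codes with $K\to\infty$ and $\log D=o(K^2)$.

### A. Active Slots

Let $x_{j,t}(m,G)=f_{j,t}(m,H^{t-1},G)$ be the symbol that would be sent in slot $t$ if the current matrix were $G$. A *test slot* is a pair $\omega=(\tau,G)$, where $\tau$ is uniform on $\{1,\dots,D\}$ and $G$ is a fresh fading matrix. They are independent of each other and of everything else. Put $\tilde X_j=x_{j,\tau}(M_j,G)$. Causality is used through the identity in law
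$$(\tau,H^{\tau-1},G)\overset{d}{=}(\tau,H^{\tau-1},H(\tau)). \tag{3}$$
In particular, $\mathbb E|\tilde X_j|^2\le P$.

For an integer $l\ge1$, let $Q_l(x)=\infty$ if $|x|>l^2$. Otherwise, let $Q_l(x)$ be a nearest point of $(100l)^{-1}\mathbb Z[\mathbf i]$.

We attach to transmitter $j$ a record $U_j^l=(U^l_{j,t})_{t\le D}$, using independent randomness in each slot. With probability $1/l$, the entry $U^l_{j,t}$ equals $(G',Q_l(x_{j,t}(M_j,G')))$ for a fresh fading matrix $G'$. Otherwise it is an erasure. Since $Q_l$ has $O(l^6)$ values, for every value of $\mathbf H$ we have
$$I(M_j;U_j^l)=D\cdot O\big(l^{-1}\log 2l\big). \tag{4}$$

For a law $\mu$ on the range of $Q_l$, define
$$\kappa_l(\mu)=\min_{z\in\mathbb C}\mu\{y\ne\infty:\ |y-z|>1/l\}.$$
This function is concave and 1-Lipschitz in total variation. For given $(\mathbf H,\omega)$, let
$$b_{j,l}=\mathbb E\,\kappa_l\big(\mathcal L(Q_l(\tilde X_j)\,|\,U^l_{j,<\tau})\big).$$
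It depends only on $(\tau,H^{\tau-1},G)$.

**Definition 3 (Active Slot):** Let $\mathcal A_k$ be the set of triples $(\tau,H^{\tau-1},G)$ for which $\operatorname{avg}_j b_{j,l}\ge1/l$ for some $l\le k$. Slot $t$ is *$k$-active* if $(t,H^{t-1},H(t))\in\mathcal A_k$.

The sets $\mathcal A_k$ increase with $k$. By (3), the expected fraction of $k$-active slots is $\mathbb P\{\mathcal A_k\}$.

From now on, the receiver index $i$ is uniform. A *sampled interferer* consists of an independent uniform index $j$, an independent copy of $M_j$, and records generated from that copy. Its received signal is $h_{ij}(t)X_j(t)$, computed from the copy. Information measures are evaluated for given $\mathbf H$, $i$ and sampled indices. An outer $\mathbb E$ averages over these variables.

**Lemma 3.** Fix $N$ and $s>0$. Let $S_t$ be either the sum of the received signals of $N$ sampled interferers, or the desired signal $h_{ii}(t)X_i(t)$. Let $U^l$ denote the corresponding records. Then, uniformly in $K$,
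$$\lim_{l\to\infty}\frac1D\,\mathbb E\sum_{t\text{ not }l\text{-active}}I(S_t;S_t+\sqrt sZ\,|\,U^l_{<t})=0.$$

*Proof:* Let $\hat x_{j,t}$ attain the minimum in $\kappa_l$ for $\mathcal L(Q_l(X_j(t))|U^l_{j,<t})$. We may take $|\hat x_{j,t}|\le3l^2$. Suppose that $t$ is not $l$-active. The event that $|X_j(t)|\le l^2$ and $|X_j(t)-\hat x_{j,t}|>2/l$ then has probability at most $1/l$, on average over $j$. Treating $|X_j(t)|>l^2$ by the power constraint, we get
$$\frac1D\,\mathbb E\sum_{t\text{ not }l\text{-active}}\operatorname{avg}_j|X_j(t)-\hat x_{j,t}|^{1/4}\le\Big(\frac2l\Big)^{1/4}+\frac{(4l^2)^{1/4}}l+\frac{4^{1/4}P}{l^{7/2}},$$
which tends to zero. Subtract the predicted signals from $S_t$ and apply Lemma 1(ii). Subadditivity of $|\cdot|^{1/8}$ and the Cauchy–Schwarz inequality, which separates the gains, show that the upper limit is at most $\gamma$. Since $\gamma$ is arbitrary, the lemma follows. ∎

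### B. Interference in the Active Slots

Let $\Lambda$ be a large integer, and put $\sigma=1/\Lambda$ and $\nu=\Lambda^{-92}/2$. Suppose that $1/\beta$ is an integer. A *$\beta$-group* consists of $1+\beta^{-77}$ sampled interferers: one leader and $\beta^{-77}$ helpers. Its observation $O_t$ is the sum of their received signals plus its own $\mathcal{CN}(0,\nu)$ noise. Its test signal is $T=\sum G_{ij}\tilde X_j$, summed over its members.

**Lemma 4.** Fix $k$ and $\eta>0$. There is $c>0$, independent of $\Lambda$, $\beta$ and $K$, with the following property. Let $\Lambda$ be sufficiently large, let $\Lambda^{-1}\le\beta\le(\log\Lambda)^{-2}$, and then let $K$ be sufficiently large. A $\beta$-group has side information $\mathcal S$, containing its indices and $O^D$, such that the characteristic function $\varphi$ of $\mathcal L(T|\mathbf H,\omega,i,\mathcal S)$ satisfies
$$\mathbb E\big[|\varphi(\xi)|\ \big|\ \mathbf H,\omega,i\big]\le e^{-c\beta^8|\xi|^2}\qquad\text{for all }|\xi|\le\beta^{-2}. \tag{5}$$
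This holds on $\mathcal A_k$, outside a set of $(\mathbf H,\omega,i)$ of probability at most $\eta/2$. Given $(\mathbf H,\omega,i)$, the variable $\mathcal S$ is generated from the group's own variables.

*Proof:* See Appendix B. ∎

A *pool* consists of $\Lambda^{90}$ coarse groups with $\beta=\beta_1=1/\lceil\log^2\Lambda\rceil$, and $\Lambda^9$ fine groups with $\beta=1/\Lambda$. Its number of interferers $N$ does not depend on $K$, and
$$\log N=90\log\Lambda+O(\log\log\Lambda). \tag{6}$$
Let $S=(S_t)_{t\le D}$ be the total received signal of the pool. For $s\in[\sigma^2,\frac12]$, let $Z^{(s)}$ be Gaussian noise with variance $s$ in the $k$-active slots and $\sigma^2$ in the others. Define
$$\iota(s)=\frac1D\,\mathbb E\,I(S;S+Z^{(s)}),\qquad\theta=\mathbb P\{\mathcal A_k\}.$$
The constants in the $O(\log\log\Lambda)$ terms below may depend on $k$.

**Lemma 5.** For fixed $k$ and $\eta$, large $\Lambda$, and then large $K$,
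$$\iota(\sigma^2)\ge92(\theta-\eta)\log\Lambda-O(\log\log\Lambda).$$

*Proof:* The noises of all the groups have total variance at most $\sigma^2$. Thus the past of $S+Z^{(\sigma^2)}$ can be generated from the past observations of the groups, and the chain rule gives
$$\iota(\sigma^2)\ge\frac1D\sum_t\mathbb E\big[\mathsf h(S_t+\sigma Z\,|\,O_{<t}\text{ of all groups})-\log\pi e\sigma^2\big].$$
The $t$-th bracket depends on the gains only through $H^t$. By (3), we may replace the actual slot by the test slot, and hence $S_t$ by the sum of the test signals. We then condition on the side information $\mathcal S$ of every group. This can only decrease the bracket, and the result is still nonnegative.

Given $(\mathbf H,\omega,i)$, the groups are independent. With probability at least $\theta-\eta$, (5) holds for both types of groups. On this event, Fourier inversion bounds the mean supremum of the conditional density by
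$$\int_{|\xi|\le1}e^{-c\Lambda^{90}\beta_1^8|\xi|^2}d\xi+\int_{1<|\xi|\le\Lambda^2}e^{-c\Lambda|\xi|^2}d\xi+\int_{|\xi|>\Lambda^2}e^{-|\xi|^2/(4\Lambda^2)}d\xi .$$
The three terms use the coarse groups, the fine groups and the noise, respectively. Their sum is $O(\Lambda^{-90}\beta_1^{-8})$. A density $f$ has entropy at least $-\log\sup f$. By Jensen's inequality, the conditional mean of the bracket on this event is at least $92\log\Lambda-O(\log\log\Lambda)$. ∎

### C. Throughput of the Network

For a vector $\mathbf N\in\mathbb C^D$ with density $f$, let $J_t(\mathbf N)=\frac14\mathbb E\|\nabla_t\log f(\mathbf N)\|^2$, where $\nabla_t$ acts on the two real coordinates of slot $t$. We use the following standard facts [12], [13]. They hold for vectors with finite second moment and a nondegenerate independent Gaussian summand.

- *De Bruijn's identity:* the derivative of $\mathsf h$ with respect to the Gaussian noise variance in slot $t$ is $J_t$.
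- Adding an independent vector does not increase $J_t$.
- For independent vectors, $J_t(\mathbf N_1+\dots+\mathbf N_R)\le R^{-2}\sum_rJ_t(\mathbf N_r)$.

**Lemma 6.** Suppose that $\limsup_K\mathbb P\{\mathcal A_l\setminus\mathcal A_k\}<\eta$ for every $l\ge k$. For all large $K$, there is a number of sampled interferers, bounded independently of $K$, whose total signal plus $\mathcal{CN}(0,\frac12)$ noise is a vector $\mathbf N$ satisfying
$$\frac1D\,\mathbb E\sum_{t\ k\text{-active}}J_t(\mathbf N)\le400\eta.$$

*Proof:* For one pool and any $l\ge k$,
$$I(S;S+Z^{(1/2)})\le I(\text{messages};U^l)+\sum_tI\big(S_t;S_t+Z_t^{(1/2)}\,\big|\,U^l_{<t}\big).$$
Given $\Lambda$, choose $l$ so large that the first term and the slots that are not $l$-active contribute at most $D$ in expectation. This is possible by (4) and Lemma 3. In the other slots, drop the conditioning and use Lemma 1(i). For large $K$, (6) gives
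$$\begin{aligned}\iota(\tfrac12)&\le\theta\log(1+2N)+\eta\log(1+N/\sigma^2)+O(\log\log\Lambda)\\&=(90\theta+92\eta)\log\Lambda+O(\log\log\Lambda).\end{aligned}$$

Let $\mathcal J(s)=\frac1D\mathbb E\sum_{t\ k\text{-active}}J_t(S+Z^{(s)})$. De Bruijn's identity reads $\iota'(s)=\mathcal J(s)-\theta/s$. Together with Lemma 5, it yields
$$\int_{\sigma^2}^{1/2}s\mathcal J(s)\frac{ds}s=\theta\log\frac{\Lambda^2}2+\iota(\tfrac12)-\iota(\sigma^2)\le184\eta\log\Lambda+O(\log\log\Lambda).$$
The measure $ds/s$ of the interval is $\log(\Lambda^2/2)$. Hence, for a sufficiently large fixed $\Lambda$, some $s$ satisfies $s\mathcal J(s)\le100\eta$.

Now add $R=\lfloor1/(2s)\rfloor$ independent pools, each with its own noise $Z^{(s)}$. We have $1/(4s)\le R\le\Lambda^2$. The total noise variance is at most $\frac12$ in every slot, and we raise it to $\frac12$ with independent noise. The required average is at most $\mathcal J(s)/R\le400\eta$. ∎

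**Theorem 1.** Fix $P$ and a fading law as in Section II-A. Every sequence of codes with $K\to\infty$ and $\log D=o(K^2)$ has $\mathfrak I\to0$. Consequently,
$$\frac{\mathfrak T}K\le o(1)+\frac{2h_b(\epsilon)}D.$$
In particular, $\mathfrak T=o(K)$ if $\epsilon\to0$ or $D\to\infty$.

*Proof:* By a diagonal argument, every subsequence has a further subsequence along which $\mathbb P\{\mathcal A_l\}$ converges for each $l$. It suffices to treat such a subsequence. The limits increase with $l$ and are at most one. Thus, for any $\eta\in(0,1)$, some $k$ satisfies the hypothesis of Lemma 6.

Take $\mathbf N$ from that lemma. Let $X_t=h_{ii}(t)X_i(t)$, and let $Z'$ be independent noise of variance $\frac12$. The sampled indices are distinct and different from $i$ with probability $1-o(1)$, whatever $i$ and $\mathbf H$ are. On this event, revealing all the remaining interfering messages turns $Y_i^D$ into $X+\mathbf N+Z'$. Therefore, for $l\ge k$,
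$$(1-o(1))D\,\mathfrak I\le\mathbb E\,I(M_i;U_i^l)+\mathbb E\,I(X;X+\mathbf N+Z'\,|\,U_i^l). \tag{7}$$

Let $Z''$ be Gaussian with variance $\eta^{-1/2}$ in the $k$-active slots, and zero elsewhere. Adding it cannot decrease entropy, so
$$\begin{aligned}I(X;X+\mathbf N+Z'|U_i^l)\le{}&\big[\mathsf h(X+\mathbf N+Z'+Z''|U_i^l)-\mathsf h(\mathbf N+Z'+Z'')\big]\\&+\big[\mathsf h(\mathbf N+Z'+Z'')-\mathsf h(\mathbf N+Z')\big]\\ \le{}&\sum_tI(X_t;X_t+Z'_t+Z''_t\,|\,U^l_{i,<t})+\eta^{-1/2}\sum_{t\ k\text{-active}}J_t(\mathbf N).\end{aligned}$$
The first bracket was bounded by revealing $\mathbf N$, and the second by de Bruijn's identity. The last sum contributes at most $400\sqrt\eta\,D$ in expectation.

Let $p_t=\mathbb E[|X_t|^2\,|\,\mathbf H,i]$. By Cauchy–Schwarz, $\frac1D\sum_t\mathbb E\sqrt{p_t}=O(1)$. We split the first sum into three parts.

- A $k$-active slot contributes at most $\log(1+\sqrt\eta\,p_t)\le\eta^{1/4}\sqrt{p_t}$. These slots give $O(\eta^{1/4})D$ in expectation.
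- A slot that is $l$-active but not $k$-active contributes at most $\log(1+2p_t)=O(p_t^{1/4})$. For large $K$, the expected fraction of such slots is at most $\eta$. By Cauchy–Schwarz, they give $O(\sqrt\eta)D$.
- For large $l$, the remaining slots and the first term of (7) give at most $\eta D$, by Lemma 3 and (4).

The implied constants here do not depend on $k$, $l$ or $\eta$. Hence $\limsup\mathfrak I=O(\eta^{1/4})$, and we let $\eta\to0$. The bound on $\mathfrak T$ follows from (1). ∎

## V. Delay-Throughput Tradeoff

We next show that the exponent $K^2$ in Theorem 1 is the correct one.

**Theorem 2.** Assume Rayleigh fading, and let $r_0=\log(1+72P)/2400$. For every $K\ge2$ and $\epsilon\in(0,\frac12]$, there is a code with rate at least $r_0$ on every link, error probability at most $\epsilon$, and delay $D\le C_P4^{K^2}/\epsilon$.

*Proof:* See Appendix C. ∎

Let $D^*(K,r,\epsilon)$ be the least delay of a code with throughput at least $rK$ and error probability at most $\epsilon$. It is infinite if there is no such code.

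**Theorem 3.** Fix $r>0$ and $\epsilon\in(0,\frac12]$ with $h_b(\epsilon)\le r/4$.

i) For every fading law as in Section II-A, there is $c>0$ such that $D^*(K,r,\epsilon)\ge e^{cK^2}$ for all large $K$.

ii) For Rayleigh fading and $r\le r_0$, we have $\log D^*(K,r,\epsilon)=\Theta(K^2)$.

*Proof:* By (1), every such code has $\mathfrak I\ge r/4$. A subsequence with $\log D^*=o(K^2)$ would contradict Theorem 1, which proves (i). Part (ii) follows from (i) and Theorem 2. ∎

*Remark 1:* The proof does not give an explicit dependence of $c$ on $r$. It uses causality and independent slots through (3), and it uses the occurrence of small gains in Appendix B. It therefore does not cover transmitters that know future gains, unit-modulus fading, or the finite field model of [6].

## VI. Conclusion

We studied the delay needed for linear throughput in a fast fading interference network at fixed power. With full causal channel knowledge and no restriction on the encoders, a delay of $e^{o(K^2)}$ permits only $o(K)$ throughput. For Rayleigh fading, a delay of $e^{O(K^2)}$ suffices for a constant rate per link. The exponential delay of interference alignment is thus a property of the network, and accepting a smaller constant rate can reduce only the constant in the exponent.

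## Appendix A: Proof of Lemma 2

The first step is the convex envelope view of strong data processing [14]. The potential in the second step is related to the chaining functionals of [15], [16].

**Step 1: Choice of $V$.** Write the law of $M$ as a finite mixture that minimizes
$$I(V;M)+B\,\mathbb E_\alpha I(M;W_\alpha|V),$$
where $V$ is the mixture label. Up to a constant, this is the mixture average of a continuous function on a simplex. The minimum is therefore attained, by Carathéodory's theorem. Comparison with a constant $V$ gives $I(V;M)\le B\rho$.

Fix a value of $V$ and work under the corresponding law of $M$. No further splitting of this component lowers the objective. For any finite-valued $T$ generated from $M$, we have $I(M;W_\alpha|T)=I(M;W_\alpha)-I(T;W_\alpha)$. Hence
$$\mathbb E_\alpha I(T;W_\alpha)\le B^{-1}I(T;M). \tag{A-1}$$

Let $F\in\mathbb R^q$ be the indicator vector of $Q$, and define
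$$\lambda=\mathbb E\big\|\mathbb E[F|\omega,\alpha,W_\alpha]-\mathbb E[F|\omega]\big\|^2\le1.$$
By Cauchy–Schwarz, it suffices to prove $\lambda\le20B^{-1/2}$.

**Step 2: A potential.** A *chain* is a sequence of finite-valued variables $T_0,\dots,T_L$ generated from $M$, such that $T_{b+1}$ determines $T_b$ and $T_L$ determines $M$. For a law $\mu$ of $\omega$, its value is the sum of an error and a cost:
$$\sum_{b=0}^L\mathbb E_\mu\big\|F-\mathbb E[F|\omega,T_b]\big\|^2+\mathcal C,\qquad\mathcal C=\sum_{b=0}^LB2^{-b}I(T_b;M).$$
Let $\Phi(\mu)$ be the infimum of this value over all chains. Since $B2^{-L}\log|\mathcal M|\le1$, taking $T_b$ constant for $b<L$ shows that
$$0\le\Phi\le L+1. \tag{A-2}$$

Consider a chain within $\zeta\le\frac12$ of the infimum. Replace it by $(\text{constant},T_0,\dots,T_{L-2},T_L)$. The error increases by at most one, and the new cost is at most $\mathcal C/2+1$. Thus $\mathcal C\le\mathcal C/2+2+\zeta$, so $\mathcal C\le5$.

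**Step 3: Improving a chain when $\alpha$ is known.** Take such a chain and fix $\alpha$. Generate $W_\alpha$ and the chain independently given $M$. Given $W_\alpha$, draw a conditionally independent copy $(\tilde M,\tilde T_0,\dots,\tilde T_L)$. Define
$$T'_b=(T_b,\tilde T_{b+1})\quad(b<L),\qquad T'_L=(T_L,\tilde T_L).$$
This is again a chain. For $b<L$, conditional independence and data processing give $I(T'_b;M)\le I(T_b;M)+I(T_{b+1};W_\alpha)$. The cost therefore increases by at most
$$2\sum_{b=1}^LB2^{-b}I(T_b;W_\alpha). \tag{A-3}$$

Now fix $\omega$ as well. Let $\Delta_0=\mathbb E[F|T_0]-\mathbb EF$ and $\Delta_b=\mathbb E[F|T_b]-\mathbb E[F|T_{b-1}]$ for $b\ge1$. Let $\tilde\Delta_b$ be the same increments for the copy. The matrix
$$\Gamma_{cb}=\mathbb E\langle\Delta_c,\tilde\Delta_b\rangle=\mathbb E\big\langle\mathbb E[\Delta_c|W_\alpha],\mathbb E[\Delta_b|W_\alpha]\big\rangle$$
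is symmetric and has a nonnegative diagonal.

At each level $b<L$, estimate $F$ by $\mathbb E[F|T_b]+u\tilde\Delta_{b+1}$, with $u=\lambda/4$. Since $\sum_b\mathbb E\|\Delta_b\|^2\le1$, the total error decreases by at least
$$2u\sum_{1\le b\le c\le L}\Gamma_{cb}-u^2\ \ge\ u\,\mathbb E\big\|\mathbb E[F-\mathbb EF-\Delta_0\,|\,W_\alpha]\big\|^2-u^2.$$
Pinsker's inequality gives $\mathbb E\|\Delta_0\|^2\le2I(T_0;M)\le10/B$. We use $\|x-y\|^2\ge\frac12\|x\|^2-\|y\|^2$, which leaves a lower bound that does not depend on the chain. Its average over $(\omega,\alpha)$ is
$$u\Big(\frac\lambda2-\frac{10}B\Big)-u^2\ge\frac{\lambda^2}{16}-\frac3B. \tag{A-4}$$

**Step 4: Iteration.** Draw independent indices $e_1,e_2,\dots$, and let $\alpha_1,\alpha_2,\dots$ be their labels for the same $\omega$. Put $\mu_s=\mathcal L(\omega|\alpha_1,\dots,\alpha_s)$. For $s<(L+1)B$, take a $\zeta$-optimal chain for $\mu_s$ and apply Step 3 with $\alpha_{s+1}$. The result is a candidate chain for $\mu_{s+1}$.

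The pair $(\omega,\alpha_{s+1})$ has the law of $(\omega,\alpha)$, so (A-4) bounds the mean decrease in error.

Given the earlier labels, $e_{s+1}$ selects a previously selected coordinate with probability at most $sap\le1/B$. In that case we use $I(T_b;W_\alpha)\le I(T_b;M)$. Otherwise, $\alpha_{s+1}$ has its original conditional law given $e_{s+1}$, and these indices contribute at most the left side of (A-1). The mean of (A-3) is therefore at most $2\cdot5\cdot2/B$. Letting $\zeta\to0$, we obtain
$$\mathbb E\Phi(\mu_{s+1})\le\mathbb E\Phi(\mu_s)-\frac{\lambda^2}{16}+\frac{23}B.$$
Summing over the $(L+1)B$ steps and using (A-2) gives $\lambda^2\le384/B$, as required. ∎

## Appendix B: Proof of Lemma 4

Constants in this appendix may depend on $k$. Put $a=\beta^{-77}$, $\delta=\beta^{28}$ and $B=\beta^{-20}$. Let $j$ be the leader's index, $M$ its message, and $j_1,\dots,j_a$ the helpers' indices.

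Call helper $r$ *weak* if $|G_{ij_r}|\le\delta$, and let $A$ be the set of weak helpers. A gain is weak with probability $\pi_\delta=\Theta(\delta^2)$. Let $e=(i,j_1,\dots,j_a)$ and $\alpha=(e,A)$. Let $W_\alpha$ consist of $O^D$ and the messages of the helpers outside $A$.

**Step 1: Decoupling the leader.** Fix $\mathbf H$ and $j$. We apply Lemma 2 with $Q=(Q_l(\tilde X_j))_{l\le k}$. The index $e$ selects the coordinates $G_{ij_r}$ of $\omega$, so we may take $p=a/K^2$. By (2), $L=O(\log(2BD))=o(K^2)$. The hypothesis of Lemma 2 therefore holds for large $K$. This is the only place where the bound on the delay is used.

We obtain a variable $V$ whose channel depends on $(\mathbf H,j)$, but not on $i$ or $\omega$. It can be chosen measurably in $\mathbf H$, since it minimizes over a compact set an objective that is continuous on that set and measurable in $\mathbf H$. It satisfies
$$\mathbb E\,\mathrm{TV}\big(\mathcal L(Q|\omega,\alpha,V,W_\alpha),\mathcal L(Q|\omega,V)\big)=O(\beta^5). \tag{B-1}$$
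Let $\mathcal S$ consist of the indices, $V$ and $W_\alpha$.

We next bound $\rho$. If the helpers' indices are distinct, $A$ contains each helper independently with probability $\pi_\delta$, regardless of $(\mathbf H,j,e)$. Repeated indices have probability $o(1)$. By (2), replacing $A$ by a set with this law, independent of $(\mathbf H,j,e)$, changes $\mathbb E\rho$ by $o(1)D$.

After the revealed signals are subtracted, $W_\alpha$ is a noisy sum of $1+|A|$ exchangeable sampled interferers. By Lemma 1(i), this sum carries mean information $O(D\log\Lambda)$ about their messages jointly. The messages are independent, so their individual informations add up to at most the joint one. Since $\mathbb E(1+|A|)^{-1}\le1/(a\pi_\delta)=O(\beta^{21})$, we get
$$\frac{\mathbb E\,I(V;M)}D\le\frac{B\,\mathbb E\rho}D=O(\beta\log\Lambda)+o(1)=O\Big(\frac1{\log\Lambda}\Big)+o(1). \tag{B-2}$$

**Step 2: The leader remains uncertain given $V$.** Fix $\mathbf H$, $j$ and $l\le k$. Generate $U_j^l$ and $V$ independently given $M$. The chain rule gives
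$$I(V;M)\ge I(V;U_j^l)=\frac Dl\,\mathbb E_\omega I\big(V;Q_l(\tilde X_j)\,\big|\,U^l_{j,<\tau}\big).$$
By Pinsker's inequality and (B-2), adding $V$ to the conditioning changes $\mathcal L(Q_l(\tilde X_j)|U^l_{j,<\tau})$ by a mean total variation of $O((\log\Lambda)^{-1/2})+o(1)$. Removing $U^l_{j,<\tau}$ afterwards can only increase the mean of $\kappa_l$, by concavity.

We now apply Markov's inequality. On $\mathcal A_k$, outside a set of $(\mathbf H,\omega)$ of probability $O((\log\Lambda)^{-1/2})+o(1)$, some $l\le k$ satisfies
$$\operatorname{avg}_j\mathbb E\,\kappa_l\big(\mathcal L(Q_l(\tilde X_j)|V)\big)\ge\frac1{2k}.$$

Two independent samples from a law $\mu$ are both finite and more than $1/l$ apart with probability at least $\kappa_l(\mu)^2$. By Jensen's inequality and the pigeonhole principle, there are grid points $z,z'$ with $|z-z'|>1/l$ such that
$$\operatorname{avg}_jw_j\ge c_1>0. \tag{B-3}$$
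Here $w_j$ is the probability that two copies of $Q_l(\tilde X_j)$, conditionally independent given $V$, equal $(z,z')$. The quantities $l,z,z',w_j$ depend on $(\mathbf H,\omega)$, but not on $i$.

**Step 3: Two orthogonal directions.** For $u\in\{1,\mathbf i\}$, define the disc
$$\mathcal D_u=\{h:\ |h(z-z')-u\beta^2|\le\beta^2/100\}.$$
For small $\beta$, it has probability at least $c_2\beta^4$ under the fading law. For given $k$ and $\beta$, only finitely many such discs can occur.

For each of them, let $\Theta$ be the matrix with entries $\mathbf 1\{G_{ij}\in\mathcal D_u\}-\mathbb P\{h\in\mathcal D_u\}$. Its entries are independent, centered and bounded by one, so $\mathbb E\|\Theta\|^4\le\mathbb E\operatorname{tr}(\Theta\Theta^{\mathsf T})^2\le2K^3$. Moreover, for every $w\in[0,1]^K$,
$$\frac1K\sum_i\big(\operatorname{avg}_j\Theta_{ij}w_j\big)^2\le\frac{\|\Theta\|^2}{K^2}.$$
Hence, after excluding a further set of $(\mathbf H,\omega,i)$ of probability $o(1)$, (B-3) implies
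$$\operatorname{avg}_jw_j\mathbf 1\{G_{ij}\in\mathcal D_u\}\ge\tfrac12c_1c_2\beta^4\qquad\text{for both }u. \tag{B-4}$$

**Step 4: The weak helpers.** Let $\Xi=\sum_{r\in A}G_{ij_r}\tilde X_{j_r}$. The fraction of weak entries in a column of $G$ has second moment at most $\pi_\delta^2+1/K$. Averaging first over $i$ and then using Cauchy–Schwarz, we get
$$\mathbb E|\Xi|\le a\delta\sqrt{P(\pi_\delta^2+1/K)}=O(\beta^7)+o(1).$$
Therefore,
$$\mathbb P\{|\Xi|>\beta^2/100\}=O(\beta^5)+o(1). \tag{B-5}$$

**Step 5: The characteristic function.** Take two conditionally independent copies of the group given $(\mathbf H,\omega,i,\mathcal S)$. The revealed helpers cancel, so
$$T-T'=G_{ij}(\tilde X_j-\tilde X'_j)+\Xi-\Xi'.$$
Suppose that $G_{ij}\in\mathcal D_u$, that the quantized symbols equal $(z,z')$, and that $|\Xi|,|\Xi'|\le\beta^2/100$. Then $|G_{ij}|\le1.01\,l\beta^2$, and each quantization error is at most $1/(100l)$. Hence $|T-T'-u\beta^2|\le\beta^2/10$.

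Given $(\mathbf H,\omega,i)$, these conditions hold with probability at least the left side of (B-4) minus a nonnegative error. By (B-1) and (B-5), the error has mean $O(\beta^5)+o(1)$. Markov's inequality shows that, outside a further set of probability $O(\beta)+o(1)$,
$$\mathbb P\big\{|T-T'-u\beta^2|\le\beta^2/10\ \big|\ \mathbf H,\omega,i\big\}\ge c_3\beta^4\qquad\text{for both }u.$$

Let $|\xi|\le\beta^{-2}$, and choose $u$ with $|\langle\xi,u\rangle|\ge|\xi|/\sqrt2$. On the last event, $0.6\beta^2|\xi|\le|\langle\xi,T-T'\rangle|\le1.1$. Since $1-\cos x\ge x^2/3$ in this range,
$$\mathbb E\big[1-|\varphi(\xi)|^2\,\big|\,\mathbf H,\omega,i\big]=\mathbb E\big[1-\cos\langle\xi,T-T'\rangle\,\big|\,\mathbf H,\omega,i\big]\ge\tfrac1{10}c_3\beta^8|\xi|^2.$$
This gives (5) with $c=c_3/20$. The excluded sets have total probability at most $\eta/2$ when $\Lambda$, and then $K$, are large. ∎

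## Appendix C: Proof of Theorem 2

Let $m=K(K-1)$. Let $g_t\in\mathbb C^m$ be the vector of cross gains in slot $t$, and put $u_t=g_t/\|g_t\|$. The vector $u_t$ is uniform on the unit sphere and is independent of $\|g_t\|$.

Let $\phi_r(u)$ list the monomials $\sqrt{r!/\mathbf a!}\,u^{\mathbf a}$ over all multi-indices $\mathbf a$ of degree $r$. Its length is $d_r=\binom{m+r-1}r$. The multinomial theorem and the standard moments on the sphere give
$$\|\phi_r(u_t)\|=1,\qquad\mathbb E\,\phi_r(u_t)\phi_r(u_t)^*=I/d_r.$$
Put $d=d_m\le4^m$ and $d'=d_{m+1}\le2d$.

In a frame of $n=288d$ slots, transmitter $j$ holds a vector $x_j\in\mathbb C^d$ and sends $\phi_m(u_t)^{\mathsf T}x_j$. This rule is causal, and its mean power is $\|x_j\|^2/d$. The interference at receiver $i$ is $\|g_t\|$ times a fixed homogeneous polynomial of degree $m+1$ in $u_t$. The received frame is therefore $\Psi(x_i/\sqrt d,\,y_i)$ plus noise, for some $y_i\in\mathbb C^{d'}$. The rows of $\Psi$ are
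$$\psi_t=\Big(\sqrt d\,h_{ii}(t)\,\phi_m(u_t)^{\mathsf T},\ \sqrt{d'/m}\,\|g_t\|\,\phi_{m+1}(u_t)^{\mathsf T}\Big).$$

These rows are independent, with $\mathbb E\psi_t^*\psi_t=I$ and $\mathbb E\|\psi_t\|^4\le2(d+d')^2\le18d^2$. Thus, in Frobenius norm,
$$\mathbb E\|n^{-1}\Psi^*\Psi-I\|_F^2\le d/16.$$
With probability at least $\frac12$, at most $d/2$ eigenvalues of $n^{-1}\Psi^*\Psi$ are below $\frac12$. We call such a frame good for receiver $i$.

In a good frame, project the span of the corresponding eigenvectors onto the first $d$ coordinates. If $x$ is orthogonal to this projection, then $(x,y)$ is at distance at least $\|x\|$ from that span, for every $y$. Hence $\|\Psi(x/\sqrt d,y)\|^2\ge144\|x\|^2$ for every $y$.

The receiver projects away the span of the last $d'$ columns of $\Psi$, which removes all the interference. The remaining matrix acting on $x_i$ has at least $\lceil d/2\rceil$ singular values of size at least $12$. After scaling and adding noise, the receiver observes $\lceil d/2\rceil$ orthonormal coordinates of $x_i$ in noise of variance $1/144$. It discards the frames that are not good.

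We code over $b$ independent frames. Each link uses $\lceil e^{r_0nb}\rceil$ independent codewords with i.i.d. $\mathcal{CN}(0,P/2)$ entries. The information density of a frame has mean at least $\frac d4\log(1+72P)$ and variance $O(d^2)$, while $r_0n\le\frac d8\log(1+72P)$. Threshold decoding and Chebyshev's inequality give a mean error probability of $O(1/b)$ on each link. Chebyshev's inequality also shows that a codebook violates the power constraint with probability at most $1/b$.

By Markov's inequality and a union bound, all $K$ codebooks meet the power and error constraints with positive probability for some $b=O(K/\epsilon)$. The delay is $nb=O(K4^{K(K-1)}/\epsilon)\le C_P4^{K^2}/\epsilon$. ∎

## References

[1] M. Ebrahimi, M. A. Maddah-Ali, and A. K. Khandani, "Throughput scaling laws for wireless networks with fading channels," *IEEE Trans. Inf. Theory*, vol. 53, 2007.

[2] V. R. Cadambe and S. A. Jafar, "Interference alignment and degrees of freedom of the $K$-user interference channel," *IEEE Trans. Inf. Theory*, vol. 54, 2008.

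[3] A. Özgür and D. Tse, "Achieving linear scaling with interference alignment," in *Proc. IEEE ISIT*, 2009.

[4] B. Nazer, M. Gastpar, S. A. Jafar, and S. Vishwanath, "Ergodic interference alignment," *IEEE Trans. Inf. Theory*, vol. 58, 2012.

[5] J. C. Koo, W. Wu, and J. T. Gill, "Delay-rate tradeoff for ergodic interference alignment in the Gaussian case," arXiv:1001.2582, 2010.

[6] O. Johnson, M. Aldridge, and R. Piechocki, "Delay-rate tradeoff in ergodic interference alignment," arXiv:1004.0208.

[7] S. Krishnasamy, U. Niesen, and P. Gupta, "On the scaling of interference alignment under delay and power constraints," arXiv:1504.03246, 2015.

[8] G. Bresler and D. Tse, "3 user interference channel: Degrees of freedom as a function of channel diversity," in *Proc. Allerton Conference*, 2009.

[9] C. T. Li and A. Özgür, "Channel diversity needed for vector space interference alignment," *IEEE Trans. Inf. Theory*, vol. 62, 2016.

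[10] A. Montanari, "Estimating random variables from random sparse observations," *European Trans. Telecommunications*, vol. 19, 2008.

[11] R. Ahlswede and A. Winter, "Strong converse for identification via quantum channels," *IEEE Trans. Inf. Theory*, vol. 48, 2002.

[12] A. J. Stam, "Some inequalities satisfied by the quantities of information of Fisher and Shannon," *Information and Control*, vol. 2, 1959.

[13] A. Dembo, T. M. Cover, and J. A. Thomas, "Information theoretic inequalities," *IEEE Trans. Inf. Theory*, vol. 37, 1991.

[14] V. Anantharam, A. Gohari, S. Kamath, and C. Nair, "On maximal correlation, hypercontractivity, and the data processing inequality studied by Erkip and Cover," arXiv:1304.6133, 2013.

[15] A. R. Asadi, E. Abbe, and S. Verdú, "Chaining mutual information and tightening generalization bounds," arXiv:1806.03803, 2018.

[16] R. van Handel, "Chaining, interpolation, and convexity II: The contraction principle," arXiv:1610.05199, 2016.
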